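\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\bg}{\bar g}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\dt}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Td}{T_{\mathrm{deg}}}

\begin{document}

\title[Generic Ricci flow singularities]
{Ricci flow without complications:\\ generic singularities in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

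\begin{abstract}
We prove that the Ricci flow through singularities of a generic metric on a closed orientable three-manifold encounters only round points and nondegenerate neckpinches, finitely many in each bounded time interval. In particular, all of its singularities are Type-I. Each neckpinch forms with the profile found by Angenent and Knopf, and heals with the profile found by Angenent, Caputo, and Knopf. No symmetry is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Ricci flow on a closed three-manifold can become singular in several ways. A component may shrink to a round point \cite{Ham82}. A neck may pinch, as in the rotationally symmetric examples of Angenent and Knopf \cite{AK04,AK07}. Both events are Type-I: the curvature is at most $C/(T-t)$. There are also Type-II ``degenerate neckpinches'' \cite{GZ08,AIK15}, and a whole component may collapse to a circle. Hamilton arrived at the degenerate neckpinch as a borderline case between the first two events \cite[Section~3]{Ham95}, which raises the following problem.

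\begin{quote}
\textbf{Question 1.} Does a generic metric on a closed three-manifold develop only Type-I singularities?
\end{quote}

Angenent, Caputo, and Knopf continued the symmetric neckpinch past its singular time without surgery, and found its asymptotic profile \cite{ACK12}. They offered this as a model for the canonical flow through singularities that Perelman had predicted \cite[Section~13.2]{P1}. In dimension three, that flow has since been constructed by Kleiner and Lott \cite{KL17} and proved unique by Bamler and Kleiner \cite{BK22}. So one can now ask how representative the model is.

\begin{quote}
\textbf{Question 2.} For a generic initial metric, does the canonical flow follow the asymptotics of \cite{AK07} and \cite{ACK12} at every local singularity?
\end{quote}

In this paper, we answer both questions affirmatively. Only the initial metric is perturbed, and the conclusions hold at all singular times.

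Earlier results on arbitrary three-dimensional flows bound the size of the singular set. Kleiner and Lott showed that the singular times have Minkowski dimension at most $1/2$ \cite{KL18}. Fang and Li proved rectifiability of cylindrical singular sets and Perelman's diameter bound \cite{FL25}. For the fine structure of necks, Isenberg, Knopf, and \v{S}e\v{s}um treated a class of four-dimensional metrics with less than rotational symmetry \cite{IKS16}. Bamler and Lai recently developed a mode analysis near cylinders in all dimensions, with a linear--quadratic dichotomy for ancient flows \cite{BL26}. Section~\ref{sec:neck} is close in spirit to their work, although it uses a discrete iteration in weighted supremum norms, a device due to Bricmont and Kupiainen \cite{BKu94}.

The closest precedents concern other equations. Herrero and Vel\'azquez proved a genericity theorem for the semilinear heat equation \cite{HV92}. For mean curvature flow, Sun and Xue \cite{SX22} and Sun, Wang, and Xue \cite{SWX25} analyzed nondegenerate singularities. Sz\'ekelyhidi showed that these are generic at the first singular time \cite{Sz26a,Sz26b}, and Daniels-Holgate, Hershkovits, and Sz\'ekelyhidi extended this to all times \cite{DHS26}. Our overall plan is the same as in those works: a separation estimate and a counting argument remove degenerate singularities, while backward uniqueness lets the initial data control later times. For Ricci flow, one has neither barriers nor an ambient space in which to compare solutions. We use the strong stability theorem of \cite{BK22} and an iterated change of gauge instead. We must also treat pinching projective planes, which can be perturbed only through a neutral mode.

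\bigskip

The paper is arranged as follows. Section~\ref{sec:setup} collects what we need about singular Ricci flows. In Section~\ref{sec:neck}, we reduce the evolution of a neck to a recursion for two coefficients, and divide neckpinches into nondegenerate and degenerate ones. In Section~\ref{sec:through}, we follow the flow through a nondegenerate neckpinch. The resulting profile is used in Section~\ref{sec:backward} to prove backward uniqueness across the singular time. In Section~\ref{sec:generic}, we remove the degenerate neckpinches.

Our main result follows; its terms are defined in Sections~\ref{sec:setup} and~\ref{sec:neck}.

\begin{theorem}\label{thm:main}
Let $M$ be a closed orientable three-manifold and let $T_*<\infty$. For an open dense set of initial metrics in the $C^\infty$ topology, the singular Ricci flow has finitely many singular times in $[0,T_*]$. At each such time $T$, the singularities consist of finitely many components shrinking to round points and finitely many nondegenerate neckpinches, and
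\[
\limsup_{t\nearrow T}\,(T-t)\max R(\cdot,t)\le\tfrac32 .
\]
If a neckpinch occurs at time $T$, the flow has the following profile.

\textbf{Formation:} let $\tau=-\log(T-t)$, and let $\sigma$ be the round metric of curvature $1/2$ on $S^2$. In suitable charts around each neckpinch,
\[
\frac{g(t)}{T-t}=dy^2+\Bigl(1+\frac{y^2-2}{4\tau}\Bigr)\sigma+o(\tau^{-1})
\]
smoothly on compact subsets of $S^2\times\R$ as $t\nearrow T$.

\textbf{Recovery, outer and parabolic regions:} let $s=t-T$ and $\psi=\sqrt{2/R}$. As $s\searrow0$ and $\psi\to0$ with $\psi^2|\log s|/s\to\infty$, the geometry becomes cylindrical and
\[
|\nabla\psi|^2=\frac{1+o(1)}{2\,|\log(s+\psi^2/2)|}\Bigl(1+\frac{2s}{\psi^2}\Bigr).
\]

\textbf{Recovery, inner region:} where $\psi^2|\log s|/s$ stays bounded, the metrics $(|\log s|/s)\,g(t)$ converge to the Bryant soliton with maximal scalar curvature one. Moreover,
\[
\max R(\cdot,T+s)=[1+o(1)]\,\frac{|\log s|}{s}.
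\]

For a residual set of initial metrics, these conclusions hold for every $T_*$.
\end{theorem}

Since $\psi$ is asymptotically the radius of the neck, the recovery formulas are those of \cite[Theorem~1]{ACK12} with $n=2$. Thus the rotationally symmetric solution describes the generic three-dimensional flow, including its constants. The proof depends on the three-dimensional structure theory, and we make no claim in higher dimensions.

\section{Flowing through singularities}\label{sec:setup}

\subsection{Singular Ricci flows}

A metric $g$ on $M$ determines a unique singular Ricci flow $\cM=\cM(g)$ \cite{KL17,BK22}. This is a smooth four-manifold with a time function $t$, a time vector field $\partial_t$, and metrics on the slices $\cM_t$ that satisfy Ricci flow. Integral curves of $\partial_t$ are \emph{worldlines}. A time is \emph{regular} if $R$ is uniformly bounded on the nearby slices, and \emph{singular} otherwise.

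It suffices to prove Theorem~\ref{thm:main} within an open set $\cG$ of metrics having uniform bounds on curvature and injectivity radius. We fix such a set and consider only times $t\le T_*+2$. Let $\varrho\ge1$ be a smooth function of $R$ that equals $R$ where $R\ge2$ and equals $1$ where $R\le0$. Set
\[
u=1/\varrho,\qquad \beta=|\nabla u|/\sqrt u .
\]
We use the following known results.

\smallskip
(F1) The function $\varrho$ is proper on $\cM_{[0,T_*+2]}$, and the slices have bounded volume. In each component of a slice, all but finitely many worldlines extend back to time zero \cite[Theorems~1.3 and~1.13]{KL17}.

(F2) If $g_i\in\cG$, $p_i\in\cM(g_i)$, and $R(p_i)\to\infty$, then after rescaling by $R(p_i)$ a subsequence converges smoothly, on backward parabolic neighborhoods of every size, to a $\kappa$-solution \cite[Section~5]{KL17}, \cite[Lemma~3.27]{BK19}. We call this a \emph{blow-up limit}. In particular, the geometry is bounded at scale $\sqrt u$, and
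\begin{equation}\label{eq:crude}
|\nabla^j\partial_t^{\,i}u|\le C_{ij}\,u^{1-i-j/2}.
\end{equation}

(F3) An orientable noncompact $\kappa$-solution is the Bryant soliton, the shrinking cylinder, or the quotient of the cylinder by $\iota(x,y)=(-x,-y)$ \cite{Bre20}. We call the last two \emph{cylindrical}. A compact $\kappa$-solution has positive curvature and shrinks to a round point \cite{Ham82}. Unless it is round, its asymptotic soliton is cylindrical \cite{P1,P2}.

(F4) There are $E_0\ge2$ and $C$ with the following property \cite[Theorem~1.7]{BK22}. If $g,g'\in\cG$ and $|g'-g|\le\eps$, there is a time-preserving embedding $\Pi$ of $\{C\eps\varrho^{E_0}<1\}\subset\cM(g)$ into $\cM(g')$ such that
\[
|\Pi^*g'-g|\le C\eps\varrho^{E_0}.
\]
It is the identity at time zero, and its inverse evolves by harmonic map heat flow. So $\Pi^*g'$ solves Ricci--DeTurck flow with background $g$. We use these maps to define convergence of points and worldlines when $g_i\to g$.

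(F5) A solution of the Lichnerowicz heat equation $\partial_th=\Delta_Lh$ on a $\kappa$-solution vanishes if $|h|\le CR^E$ for all $t\le0$ and some $E>1$ \cite[Theorem~9.8]{BK22}.

\subsection{Necks}

Let $\cC=S^2\times\R$ carry the metric $\bg=dy^2+\sigma$, and fix $o\in\{y=0\}$. We write $\jy=(1+y^2)^{1/2}$, and $|f|_m$ for the pointwise sum of the norms of $f,\bar\nabla f,\dots,\bar\nabla^mf$. A \emph{chart of scale} $r$ is a local diffeomorphism $\Psi$ from a segment of $\cC$ into a time slice. Its \emph{metric} is $G=r^{-2}\Psi^*g$. Charts need not be injective. A point $p$ is a \emph{$\delta$-neck} if there is a chart on $|y|\le1/\delta$ with $\Psi(o)=p$ and $|G-\bg|_{[1/\delta]}\le\delta$.

Fix $\delta_0$ so small that $\delta_0$-necks are far from round and satisfy $|\partial_t(1/R)+1|\le1/2$. A worldline is \emph{pinching at time} $T$ if it ends at time $T$ and consists of $\delta_0$-necks near its end. Two such worldlines belong to the same \emph{neckpinch} if their distance is $O(\sqrt{T-t})$.

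The next lemma is a variant of the neck stability theorem of \cite[Section~6]{KL17}.

\begin{lemma}\label{lem:stable}
For every $\delta>0$, there are $\delta'>0$ and $R_0<\infty$ such that the backward worldline of a $\delta'$-neck consists of $\delta$-necks as long as $R\ge R_0$. All blow-up limits along a pinching worldline are cylindrical.
\end{lemma}

\begin{proof}
Let $q_i$ precede $p_i$ on a worldline, with only $\delta_0$-necks between them and $R(q_i)\to\infty$. Assume either that $R(p_i)/R(q_i)\to\infty$, or that $p_i$ is a $\delta_i$-neck with $\delta_i\to0$. We claim that the limits at $q_i$ are cylindrical.

If $R(p_i)/R(q_i)$ is bounded, the limit at $q_i$ is part of the cylindrical limit at $p_i$. Otherwise, apply (F2) at intermediate points and diagonalize. The limit at $q_i$ then extends to a flow that blows up in finite time along a worldline of necks, and is a $\kappa$-solution up to each earlier time. The Bryant soliton is eternal, and compact $\kappa$-solutions become round. So the claim follows from (F3).

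The claim gives the second assertion directly. For the first, take $\delta<\delta_0$ and argue by contradiction, with $q_i$ the point where the $\delta$-neck condition is first lost going backward.
\end{proof}

We will choose $\delta_1\le\delta_0$ in Section~\ref{sec:dichotomy}, and let $\delta_2$ be the corresponding $\delta'$. Since $\partial_tu$ is close to $-1$ on necks, (F1) and (F4) then give the following.

\smallskip
(F6) If $g_i\to g$ and $p_i\in\cM(g_i)$ are $\delta_2$-necks with $R(p_i)\to\infty$ and $t(p_i)\to T$, then their worldlines subconverge to a worldline of $\cM(g)$ pinching at time $T$.

\subsection{The linearized flow}

We need a linear version of the maximum principle in \cite[Section~9]{BK22}.

\begin{lemma}\label{lem:max}
Let $E\ge2$. If $\partial_th=\Delta_Lh$ on $\cM_{[t_0,t_1]}$ and $\varrho^{-E}|h|$ is bounded, then
\[
\sup\varrho^{-E}|h|\le C_E\sup_{\cM_{t_0}}\varrho^{-E}|h| .
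\]
\end{lemma}

\begin{proof}
If not, there are $A_i\to\infty$ and solutions $h_i$ such that $Q_i=e^{-A_it}\varrho^{-E}|h_i|$ has supremum $1$, while its initial supremum tends to $0$. Choose $p_i$ with $Q_i(p_i)\ge1/2$. Rescale at $p_i$ by $\max\{\varrho(p_i),A_i\}$, and normalize $|h_i|(p_i)=1$. A subsequence converges to a nonzero solution $h$ that is ancient or has zero initial data.

If $A_i/\varrho(p_i)\to\infty$, then $h$ solves the Euclidean heat equation and $|h|\le2e^t$. Otherwise $h$ lives on a $\kappa$-solution and $|h|\le CR^E$. The maximum principle, or (F5) in the ancient $\kappa$-solution case, gives $h=0$.
\end{proof}

Difference quotients in (F4) show that each smooth symmetric tensor $\xi$ on $M$ is the initial value of a solution $h_\xi=O(\varrho^{E_0})$. By Lemma~\ref{lem:max}, it is unique. Hence if $g_i\to g$, $\eps_i\to0$, and $(g_i'-g_i)/\eps_i\to\xi$ smoothly, then
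\begin{equation}\label{eq:derivative}
(\Pi_i^*g_i'-g_i)/\eps_i\to h_\xi
\end{equation}
smoothly on compact sets. In the same way, one can solve the linear equation starting from any regular time.

\section{The evolution of a neck}\label{sec:neck}

\subsection{One step along a worldline}

Let $H_0=1$, $H_1=y$, and $H_2=y^2-2$. These are orthogonal for the probability measure $d\mathfrak m=c\,e^{-y^2/4}dy$. For a symmetric tensor $h$ on $\cC$, let $\omega(h)(y)$ be the average of $\frac12\mathrm{tr}_\sigma h$ over $S^2\times\{y\}$. The operator $\cL$ used below is described in Appendix~\ref{app:cyl}.

We will choose constants $\lambda\gg1$, $\theta\ll1$, and $\bar\eta,\bar r\ll1$, in that order, and put $\Lambda=2\log\lambda$. A point $p$ has \emph{state} $(r,a,b,\eta)$ if $|b|\le\theta\eta$ and $|a|\le\theta\eta^2$, and if there is a chart of scale $r$ on $|y|\le1/\eta$ with $\Psi(o)=p$ and
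\begin{gather*}
G=\bg+(bH_1+aH_2)\sigma+w,\qquad |w|_8<\theta\eta^3\jy^3,\\
\Bigl|\int_{|y|\le1/\eta}\omega(w)H_j\,d\mathfrak m\Bigr|<\eta^6\qquad(j=1,2).
\end{gather*}
We write $\mu=|a|+|b|$.

\begin{lemma}\label{lem:step}
Suppose that $p$ has a state with $\eta\le\bar\eta$ and $r\le\bar r$. Then its worldline persists for a time $(1-\lambda^{-2})r^2$, after which it has a state with
\begin{equation}\label{eq:step}
\begin{aligned}
r'&=\lambda^{-1}r\,[1+O(\eta^3)],&
a'&=a-4\Lambda a^2+O(\mu^3+\mu\eta^3+\eta^6),\\
b'&=\lambda b+O(\mu^2+\eta^6),&
\eta'&=\max\bigl\{\eta/2,\ |b'|/\theta,\ (|a'|/\theta)^{1/2}\bigr\}.
\end{aligned}
\end{equation}
Normalize $r=1$ and $t(p)=0$. Then throughout this step, one has on the worldline
\begin{equation}\label{eq:readout}
\begin{gathered}
u=1-t+O(|a|+b^2+\eta^3),\qquad du=b\,dy+O(\eta^3),\\
\nabla^2u=2a\,dy^2+\tfrac12b^2\sigma+O(\eta^3),
\end{gathered}
\end{equation}
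in charts where the metric there is $dy^2+(1-t)\sigma+O(\eta^2)$. Moreover, $|\nabla\Rm|=O(\eta)$ and
\begin{equation}\label{eq:readout2}
|\partial_tu+1|+|\partial_t^2u|+|\nabla\partial_tu|+|\nabla^3u|+|\Rm(\partial_y,\cdot,\cdot,\cdot)|=O(\eta^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $t_1=1-\lambda^{-2}$ and $\bg(t)=dy^2+(1-t)\sigma$. In this proof, $C$ may depend on $\lambda$ but not on $\theta$.

\emph{An approximate solution.} On $|y|\le1/\eta$, define
\[
\hat u=1-t+by+a(y^2-2+2t),\qquad \hat g=dy^2+\hat u\sigma,\qquad
J=\int_0^y\Bigl(\frac{2a}{\hat u}-\frac{\hat u_y^2}{2\hat u^2}\Bigr)dy .
\]
One has $\Rc(\hat g)=-J_y\,dy^2+\frac12(1-2a)\sigma$, and therefore
\[
\partial_t\hat g+2\Rc(\hat g)+L_{J\partial_y}\hat g=J\hat u_y\sigma .
\]
Here $L$ is the Lie derivative. The error satisfies
\begin{equation}\label{eq:source}
|J\hat u_y|_m\le C_m\theta^2\eta^3\jy,\qquad
J\hat u_y=\frac{2aby+4a^2y^2}{1-t}+O(\mu^3\jy^4).
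\end{equation}

\emph{Choice of gauge.} Initially $|G-\bg|_8\le C\theta$. If $\theta,\bar\eta,\bar r$ are small, the worldlines through $|y|\le0.9/\eta$ persist until $t_1$, and the flow on them is as close to $\bg(t)$ in $C^6$ as we wish. Indeed, (F1) and \eqref{eq:crude} extend them for a time comparable to $u$. As $\theta,\bar\eta,\bar r\to0$, any pointed limit is a complete flow of bounded curvature starting from $\bg$, so it is $\bg(t)$. Finitely many repetitions reach $t_1$.

Extend this flow, $\hat g$, and $J$ to $\cC$ by cutting off to $\bg(t)$, $\bg(t)$, and $0$. Starting from the identity, solve harmonic map heat flow from the first metric to the pullback of $\hat g$ under the flow of $J\partial_y$. For such small data, the solution consists of diffeomorphisms on $[0,t_1]$. After composing with the flow of $J\partial_y$, the Ricci flow takes the form $\hat g+w$. Its worldlines have velocity $J\partial_y+O(|w|_1)$. On $|y|\le0.8/\eta$, the small tensor $w$ satisfies
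\[
(\partial_t-\Delta_{L,\bg(t)})w=-J\hat u_y\sigma+\mathcal E,\qquad
|\mathcal E|_m\le C_m\bigl(|b|\jy+|a|\jy^2+|w|_{m+2}\bigr)|w|_{m+2}.
\]
Regard this as a linear parabolic system for $w$. The influence of the lateral boundary on $|y|\le0.7/\eta$ is $O(e^{-c/\eta})$. So Schauder estimates with the weight $\jy^3$ give
\begin{equation}\label{eq:wbound}
|w|_m\le C_m\theta\eta^3\jy^3
\end{equation}
there. This holds for $m\le7$ at all times, and for every $m$ when $t\ge t_1/2$. Consequently $\mathcal E$ and its corresponding derivatives are bounded by $C_m\theta^2\eta^3\jy^3$. Also $\mathcal E=O((\mu\eta^3+\eta^6)\jy^6)$.

\emph{The end of the step.} Multiply the metric at $t_1$ by $\lambda^2$, and use $\lambda y$ as the new axial coordinate. Then $\hat g$ becomes $\bg+(\lambda bH_1+aH_2)\sigma$. Apply Duhamel's formula to a cutoff of $w$. By \eqref{eq:semigroup}, the contribution of $w(0)$ on the new segment $|y|\le3/\eta$ is
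\[
c_0\sigma+c_1dy^2+f\sigma+O(\eta^6)H_1\sigma+O(\eta^6)H_2\sigma+w_1 .
\]
Here $f$ is a first spherical harmonic and $c_0,c_1,f=O(\eta^3)$. The tensor $w_1$ is orthogonal to all of these modes, and $|w_1|_8\le C_0\lambda^{-1}\theta\eta^3\jy^3$ with $C_0$ independent of $\lambda$.

The two source terms contribute at most $C\theta^2\eta^3\jy^3$. By \eqref{eq:source} and $\int_0^{t_1}dt/(1-t)=\Lambda$, their $H_2\sigma$ coefficient is $-4\Lambda a^2+O(\mu^3+\mu\eta^3+\eta^6)$. Their $H_1\sigma$ coefficient is $O(\mu^2+\eta^6)$.

Remove $c_0$ by changing the scale, $c_1$ by dilating $y$, and $f$ by a conformal map of $S^2$. Then return the worldline to $o$ by an isometry of $\cC$. Each operation has size $O(\eta^3)$, so together they create errors $O(\mu\eta^3\jy^2+\eta^6\jy^4)$. Finally, absorb into $b'$ and $a'$ the $H_1\sigma$ and $H_2\sigma$ components of the remainder on $|y|\le2/\eta$. With $\lambda$ large, then $\theta$ small, then $\bar\eta$ small, what is left is less than $\theta(\eta/2)^3\jy^3$. One has $\eta/2\le\eta'\le C\eta$, and restriction to $|y|\le1/\eta'$ changes the orthogonality integrals only by a Gaussian tail. This proves \eqref{eq:step}.

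The scalar curvature of $\hat g$ is $(1-4a)/\hat u+\hat u_y^2/(2\hat u^2)$. Thus on $|y|\le1$, with derivatives,
\[
u=\hat u+4a(1-t)-\tfrac12b^2+O(\eta^3).
\]
The radial sectional curvature of $\hat g$ is $-J_y/2=O(\eta^2)$, and the worldline stays within $O(\eta^3)$ of $o$. The remaining estimates follow.
\end{proof}

From the second step on, \eqref{eq:wbound} holds for all $m$ throughout each step.

\subsection{Two kinds of neckpinch}\label{sec:dichotomy}

Formula \eqref{eq:readout}, evaluated at the new point, shows that
\begin{equation}\label{eq:detect}
\eta'\le\max\bigl\{\eta/2,\ C(\beta+|\nabla^2u|^{1/2})\bigr\}.
\end{equation}
Choose $\delta_1$ so that each $\delta_1$-neck has a state $(r,0,0,\bar\eta)$ and makes the second entry in \eqref{eq:detect} smaller than $\bar\eta$. Lemma~\ref{lem:step} can then be iterated along any worldline of $\delta_1$-necks of high curvature. We obtain states $(r_k,a_k,b_k,\eta_k)$ at times $t_k$. The condition
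\begin{equation}\label{eq:dominant}
\mu\ge\eta^3
\end{equation}
says that the two explicit modes dominate the remainder.

\begin{lemma}\label{lem:dichotomy}
Condition \eqref{eq:dominant} is preserved by the iteration. When it holds, the condition $|b|\ge|a|$ is also preserved, and implies $b'=\lambda b\,[1+O(|b|)]$.

Along a pinching worldline, exactly one of the following occurs.

\textbf{Nondegenerate case:} \eqref{eq:dominant} holds at some step. Then for large $k$,
\[
a_k=\frac{1+o(1)}{4\Lambda k},\qquad b_k=O(a_k^2),\qquad \eta_k^2=a_k/\theta .
\]

\textbf{Degenerate case:} $\mu_k<\eta_k^3$ and $\eta_k=2^{-k}\eta_0$ for all $k$.
\end{lemma}

\begin{proof}
Under \eqref{eq:dominant}, one has $a'=a+O(\mu^2)$ and $b'=\lambda b+O(\mu^2)$. Hence $\mu'\ge(\eta/2)^3$. If $\eta'>\eta/2$, then in any case $\mu'\ge\theta\eta'^2\ge\eta'^3$. This proves the first assertions. It also shows that $\eta_k$ halves at every step if \eqref{eq:dominant} never holds.

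Suppose that \eqref{eq:dominant} holds along a pinching worldline. Lemma~\ref{lem:stable} and \eqref{eq:detect} give $\eta_k\to0$. Thus $|b_k|<|a_k|$, since otherwise $b_k$ would grow geometrically. It follows that $a_{k+1}/a_k\to1$, so eventually $\eta_k^2=|a_k|/\theta$. Now
\[
a_{k+1}=a_k-4\Lambda a_k^2+O(|a_k|^{5/2}),
\]
which gives $1/a_{k+1}-1/a_k\to4\Lambda$. A bounded solution of $b_{k+1}=\lambda b_k+O(a_k^2)$ is $O(a_k^2)$.
\end{proof}

By \eqref{eq:readout}, $|\nabla^2u|$ decays like $1/k$ in the first case and exponentially in the second. So the distinction is independent of all choices. In either case, \eqref{eq:step} gives
\begin{equation}\label{eq:scale}
T-t_k=r_k^2[1+O(\eta_k^3)],\qquad -\log r_k^2=[1+o(1)]\Lambda k .
\end{equation}
In the nondegenerate case, the formula for $\hat g$ now yields the formation profile of Theorem~\ref{thm:main}.

Let $\Td(g)$ be the infimum of $T_*+1$ and the times at which degenerate worldlines of $\cM(g)$ pinch.

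\begin{lemma}\label{lem:lsc}
The function $\Td$ is lower semicontinuous on $\cG$. If $\Td(g)\le T_*$, then a degenerate worldline pinches at time $\Td(g)$.
\end{lemma}

\begin{proof}
Let $g_i\to g$, and let $\gamma_i$ be degenerate worldlines pinching at times $T_i\to T$. By (F6), they subconverge to a worldline $\gamma$ pinching at $T$. If $\gamma$ were nondegenerate, some late point of it would have a state satisfying \eqref{eq:dominant}. Having a given state is an open condition. So $\gamma_i$ would have the same state for large $i$, and would be nondegenerate. Both assertions follow.
\end{proof}

\subsection{Charts at a degenerate neckpinch}

Let $\Psi_\tau$ be charts of scale $e^{-\tau/2}$ at times $t=T-e^{-\tau}$, smooth in space and Lipschitz in $\tau$. Worldlines appear in them as integral curves of a vector field $Y+V$, where $Y=\frac y2\partial_y$. Ricci flow becomes
\begin{equation}\label{eq:rescaled}
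\partial_\tau G+L_{Y+V}G=G-2\Rc(G).
\end{equation}
We call the image of $|y|\le1$ the \emph{core}.

\begin{lemma}\label{lem:charts}
There are constants $\alpha\in(0,\frac14)$ and $C_m$ with the following property. For every degenerate worldline $\gamma$, there is an integer $N$ such that for $\tau>N$ one has charts on $|y|<e^{\alpha\tau}$ with
\[
|G-\bg|_m+|V|_m\le C_me^{-\alpha\tau},
\]
in which $\gamma$ lies in $|y|\le e^{-\alpha\tau}$. Either all these charts are embeddings, or all descend to embeddings of the quotient by $\iota$.
\end{lemma}

We then call $\gamma$ \emph{$N$-degenerate}, and \emph{two-sided} or \emph{one-sided}, respectively. We always take $N$ large. By Arzel\`a--Ascoli, a limit of $N$-degenerate worldlines of one type is $N$-degenerate of that type.

\begin{proof}
Use the charts from the proof of Lemma~\ref{lem:step}, rescale them using \eqref{eq:scale}, and spread each final correction over the preceding step. The errors are $O(8^{-k}\jy^3)$ on $|y|\le c\,2^k$. This gives the estimates for small $\alpha$ and large $N$.

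Going backward, the flow of $Y+V$ contracts $y$ at the rate $1/2>\alpha$. For a fixed large $\tau_0$, it therefore carries the entire domain of each sufficiently late chart into $|y|\le1$ at time $\tau_0$. So if $\Psi_{\tau_0}$ is injective there, all late charts are injective.

Otherwise, the blow-up limit along $\gamma$ is $\cC/\iota$. Near the core, $\Psi_\tau$ then identifies points by an isometric involution of $G$. Transported by the flow of $Y+V$, this involution accounts for all identifications in late charts. Because it is an isometry of $G$, it differs from some map $(x,y)\mapsto(-x,2y_0-y)$ by $O(e^{-\alpha\tau}\jy^2)$. Here $y_0$ is bounded and $y_0(\tau+1)=e^{1/2}y_0(\tau)+O(e^{-\alpha\tau})$, so $y_0=O(e^{-\alpha\tau})$. If $\iota'$ denotes the involution, the map taking $z$ to the $\bg$-midpoint of $z$ and $\iota\iota'z$ conjugates $\iota'$ to $\iota$. Make this change of chart and decrease $\alpha$.
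\end{proof}

\section{Passing through a nondegenerate neckpinch}\label{sec:through}

In this section, we fix a flow and a time $T$ at which \emph{every pinching worldline is nondegenerate}. We write
\[
s=t-T,\qquad F=u+s,\qquad \ell=|\log s|\quad(s>0).
\]
One may think of $T+F$ as the time at which a neck would vanish if it were an exact cylinder.

\subsection{The shape of the necks}

\begin{lemma}\label{lem:profile}
Let $p_i$ be $\delta_2$-necks with $s\to0$ and $u\to0$. Along a subsequence, either
\begin{equation}\label{eq:center}
s<0,\qquad\beta\to0,\qquad u=[1+o(1)]\,|s|,
\end{equation}
or else $F>0$ and
\begin{equation}\label{eq:gradient}
|\nabla u|^2=[1+o(1)+O(\beta)]\,\frac{F}{|\log F|},
\end{equation}
where the factor in brackets lies in $[\frac12,2]$.

If $s\ge0$, then with $n=\nabla u/|\nabla u|$ one also has
\begin{equation}\label{eq:hessian}
\nabla^2u=\frac{1+o(1)}{2|\log F|}\,n\otimes n+\frac{\beta^2}2(g-n\otimes n)+O(\beta^3),
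\end{equation}
as well as $u^{3/2}|\nabla\Rm|\le C\beta$ and
\begin{equation}\label{eq:higher}
|\partial_tu+1|+u|\partial_t^2u|+\sqrt u\,\bigl(|\nabla\partial_tu|+|\nabla^3u|\bigr)+u|\Rm(n,\cdot,\cdot,\cdot)|\le C\beta^2 .
\end{equation}
\end{lemma}

\begin{proof}
By (F6), the worldlines $\gamma_i$ of $p_i$ converge to a nondegenerate worldline $\gamma$. Follow $\gamma_i$ in the charts of $\gamma$, starting from a large fixed step. While its axial coordinate satisfies $|y_k|<\log k$, the proof of Lemma~\ref{lem:step} gives $y_{k+1}=\lambda y_k+o(1)$. If $p_i$ is reached during this stage, then \eqref{eq:center} holds.

Otherwise there is a first step $k=k(i)\to\infty$ at which $\log k\le|y_k|\le2\lambda\log k$. Write $r,a,b,\eta$ for the state of $\gamma$ at this step. Recenter the chart at $\gamma_i$, and expand the polynomial $1+bH_1+aH_2$ about $y_k$. After rescaling and restoring orthogonality, we get a state for $\gamma_i$ with
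\begin{gather*}
\tilde r_0^2=r^2(1+by_k+ay_k^2),\qquad \tilde\eta_0=C|y_k|\eta,\\
\tilde a_0=[1+o(1)]a,\qquad \tilde b_0=[1+o(1)]\,2ay_k .
\end{gather*}
Here we used $\tilde\eta_0^3=o(a)$. This state satisfies \eqref{eq:dominant} and $|\tilde b_0|\ge|\tilde a_0|$.

Now iterate along $\gamma_i$, at times $\tilde t_j$. By Lemma~\ref{lem:dichotomy}, the $\tilde b_j$ grow geometrically and $\tilde\eta_j^3\le2|\tilde b_j|$. Summing the errors in \eqref{eq:step} gives
\begin{equation}\label{eq:conserved}
\tilde r_j\tilde b_j=[1+O(|\tilde b_j|)]\,\tilde r_0\tilde b_0,\qquad
\tilde t_j+\tilde r_j^2=t_k+\tilde r_0^2+O(r^2a|y_k|).
\end{equation}
There are at most $C|\log a|$ steps. We claim that
\begin{equation}\label{eq:atrack}
\tilde a_j=[1+o(1)]a+O(|\tilde b_j|^3),\qquad
\tilde\eta_j\le2^{-j}\tilde\eta_0+C(\sqrt a+|\tilde b_j|).
\end{equation}
As long as $|\tilde a_j|\le2a+\tilde b_j^2$, the second estimate follows from \eqref{eq:step}, and the increments of $\tilde a_j$ are $O(\tilde\eta_0^4+|\tilde b_j|^3)$. Since $\tilde\eta_0^4|\log a|=o(a)$, their sum gives the first estimate and closes the induction.

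Let $p_i$ lie in step $j$. By \eqref{eq:atrack}, one has $\tilde\eta_j^3=[o(1)+O(\tilde b_j^2)]|\tilde b_j|$. So $\beta$ is comparable to $|\tilde b_j|$. Equations \eqref{eq:readout}, \eqref{eq:scale}, and \eqref{eq:conserved} yield
\[
F=[1+o(1)]\,r^2ay_k^2,\qquad |\nabla u|^2=[1+o(1)+O(\beta)]\,4aF .
\]
In particular, $|\log F|=[1+o(1)]\Lambda k=[1+o(1)]/(4a)$. This proves \eqref{eq:gradient}.

If $s\ge0$, then $F\ge u$, so $\tilde b_j^2\ge ca$. Thus $\lambda^j\ge c\sqrt k/\log k$, which implies $2^{-j}\tilde\eta_0=o(\sqrt a)$. Hence $\tilde\eta_j\le C\beta$. The remaining assertions follow from \eqref{eq:readout}, \eqref{eq:readout2}, and \eqref{eq:atrack}.
\end{proof}

\subsection{The flow near the singular time}

\begin{theorem}\label{thm:through}
If every worldline pinching at time $T$ is nondegenerate, then all times near $T$, other than $T$ itself, are regular. All conclusions of Theorem~\ref{thm:main} concerning the time $T$ hold.
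\end{theorem}

\begin{proof}
We examine the possible blow-up limits of a sequence with $s\to0$ and $u\to0$.

Suppose that the limit is cylindrical. For $s<0$, either alternative in Lemma~\ref{lem:profile} gives $R\le[1+o(1)]/|s|$. For $s\ge0$, formula \eqref{eq:gradient} holds with $\beta\to0$. So $\nabla u\ne0$, and $u\ell/s\to\infty$ if $s>0$.

Suppose that the limit is the Bryant soliton. Apply Lemma~\ref{lem:profile} at points converging to a point at a large distance $D$ from its tip. There $\beta$ has a positive limit, so \eqref{eq:gradient} holds and $u=|\nabla u|^2/\beta^2=o(F)$. Therefore $s>0$ and $F=[1+o(1)]s$. Letting $D\to\infty$ and using \eqref{eq:bryant}, we find that the curvature at the tip is $[1+o(1)]\ell/s$.

Suppose that the limit is compact and not round. Go backward in time in the limit and diagonalize. By (F3), this gives compact components with finite fundamental group, at times tending to $T$, on which $\min R\to\infty$ and all blow-up limits are noncompact. A closed manifold consisting entirely of necks is covered by $S^2\times\R$. So one of these limits is the Bryant soliton, and hence $s>0$. The limit at a minimum point of $R$ cannot be the Bryant soliton, so it is cylindrical. But $\nabla u=0$ at that point, which is a contradiction.

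Suppose that the limit is round. Follow the component backward until it loses a fixed small pinching condition or its curvature falls to a fixed large value. This must happen at bounded curvature, since otherwise we would obtain a compact nonround limit. By (F1), only finitely many such components occur. They shrink to round points at time $T$, with $(T-t)R\to3/2$ \cite{Ham82}.

Thus $R\le[\frac32+o(1)]/|s|$ before $T$ and $R\le[1+o(1)]\ell/s$ after $T$. The inner profile has been proved, and \eqref{eq:gradient} is the outer profile because $|\nabla\psi|^2=\beta^2/2$.

If a neckpinch occurs, start the second stage of the proof of Lemma~\ref{lem:profile} at $y_k=\log k$. The iteration continues until $|\tilde b_j|$ has a definite size. By then $u<F$, so the worldline has crossed time $T$, where $u=F$. Letting $k\to\infty$, we see that $R$ is unbounded on $\cM_T$. Hence $\max R\to\infty$ as $s\searrow0$. At the maximum points $\nabla u=0$, so their limit is the Bryant soliton. This gives the asserted rate.

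Finally, suppose that there are infinitely many neckpinches at time $T$. By (F6), worldlines $\gamma_i$ representing distinct ones converge to a pinching worldline $\gamma$. For large $i$, they never enter the second stage in Lemma~\ref{lem:profile}, since $\tilde b_j$ cannot grow geometrically forever. The recursion $y_{k+1}=\lambda y_k+o(1)$ then forces $y_k$ to be bounded. So $\gamma_i$ and $\gamma$ belong to the same neckpinch, a contradiction.
\end{proof}

The singular times form a closed set. Theorem~\ref{thm:through} therefore shows that only finitely many lie in any compact subinterval of $[0,\Td(g))$.

\section{Backward uniqueness across a neckpinch}\label{sec:backward}

\subsection{Outline of the argument}

We keep the hypothesis and notation of Section~\ref{sec:through}. In this section only, $\tau=-t$. Let $D_\tau$ be the time derivative of tensors in Uhlenbeck's orthonormal frames. The adjoint of the Lichnerowicz heat equation is
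\begin{equation}\label{eq:adjoint}
D_\tau k=\Delta k+2\Rm(k)-Rk .
\end{equation}

\begin{theorem}\label{thm:backward}
If $k$ solves \eqref{eq:adjoint} for small $s>0$, and $\|k\|_{L^2}=O(s^m)$ for every $m$, then $k=0$ for small $s>0$.
\end{theorem}

We use logarithmic convexity \cite{AN67}, in the weighted form of \cite{EKPV08}. The curvature, of size $\ell/s$, is too large for the unweighted argument. Our weight will be convex enough on the caps to overcome it, yet bounded by a power of $1/s$.

Given a function $\varphi$, put $w=e^\varphi k$ and define
\begin{gather*}
\cD=D_\tau+2\nabla_{\nabla\varphi}+\Delta\varphi+R/2,\qquad S=\Delta+U+P,\\
U=|\nabla\varphi|^2+\varphi_\tau,\qquad P=2\Rm-R/2 .
\end{gather*}
Then $\cD w=Sw$. For any two tensors, $\frac d{d\tau}\int\langle w_1,w_2\rangle=\int\langle\cD w_1,w_2\rangle+\langle w_1,\cD w_2\rangle$. Let $\cH=\int|w|^2$ and $I=\int\langle Sw,w\rangle$. Commuting $\cD$ with $\nabla$, one finds that $\cH_\tau=2I$ and $I_\tau=2\int|Sw|^2+\cK$, where
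\[
\cK=\int(2\Rc+4\nabla^2\varphi)(\nabla w,\nabla w)+\langle(\dot U+\dot P)w,w\rangle+B*w*\nabla w .
\]
The dot denotes $D_\tau+2\nabla_{\nabla\varphi}$, and
\begin{gather}
\dot U=\varphi_{\tau\tau}+4\langle\nabla\varphi,\nabla\varphi_\tau\rangle+(4\nabla^2\varphi-2\Rc)(\nabla\varphi,\nabla\varphi),\label{eq:Udot}\\
|\dot P|\le C\bigl(u^{-2}+|\nabla\varphi||\nabla\Rm|\bigr),\notag\\
|B|\le C\bigl(|\nabla\Rm|+|\Rm(\nabla\varphi,\cdot,\cdot,\cdot)|+|\nabla\Delta\varphi|\bigr).\notag
\end{gather}

\begin{lemma}\label{lem:weight}
There is a weight with $0\le\varphi\le C\ell$ such that for small $s>0$ and every $w$,
\begin{equation}\label{eq:convexity}
\cK-\frac{I}{2s}\ge-\frac{C}{s^2}\,\cH .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:backward}]
Suppose that $\cH>0$ at some small $s_1$. By Cauchy--Schwarz and \eqref{eq:convexity}, the quotient $\cN=I/\cH$ satisfies $\cN_\tau\ge\cN/(2s)-C/s^2$. Hence $(\sqrt s\,\cN)_\tau\ge-Cs^{-3/2}$, so $\cN\ge-C'/s$ for $s<s_1$. It follows that $\cH\ge cs^{2C'}$. Since $e^\varphi\le s^{-C}$, this contradicts the decay of $k$.
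\end{proof}

\subsection{Construction of the weight}

\begin{proof}[Proof of Lemma~\ref{lem:weight}]
We choose large constants $Z$, $A$, $K$ in that order, and then take $s$ small. Define
\[
z=\frac{u\ell}s,\qquad\Gamma(z)=\int_0^z\exp(-A\zeta^{-1/4})\,d\zeta,\qquad v=\frac{\Gamma(z)}\ell,\qquad\varphi=\ell\int_0^vf .
\]
Here $f$ is a smooth positive function that equals $K$ on $[0,1]$. We choose it so that
\[
\nu=-(1+v)f'/f
\]
lies in $[0,\frac54]$, is at most $\frac12$ wherever $f\ge\frac1{100}$, and equals $\frac54$ for large $v$. Then $f$ is integrable, so $\varphi\le C\ell$.

The integrand on the left of \eqref{eq:convexity} is at least
\begin{multline}\label{eq:integrand}
\Bigl(2\Rc+4\nabla^2\varphi+\frac g{2s}\Bigr)(\nabla w,\nabla w)\\
+\Bigl(\dot U-\frac U{2s}-|\dot P|-\frac{|P|}{2s}\Bigr)|w|^2-C|B||w||\nabla w| .
\end{multline}
We estimate it in three regions.

\smallskip
\textbf{The outer region $(v\ge\ell^4)$.} Here $\ell\int_v^\infty f\le C$. By \eqref{eq:crude}, one has $|\nabla^j\partial_\tau^i\varphi|\le Cs^{-i}u^{-j/2}$ for $1\le i+j\le3$. Since $u\ge s\ell^4$, we get $|\Rc|+|\nabla^2\varphi|=o(1/s)$ and $|B|\le Cs^{-3/2}$. The coefficient of $|w|^2$ is $O(s^{-2})$. So \eqref{eq:integrand} is at least $-Cs^{-2}|w|^2$.

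\smallskip
\textbf{The parabolic region $(1\le v\le\ell^4)$.} Here $z\ge\ell$, so $v=[1+o(1)]u/s$, and this relation may be differentiated in $u$ and $s$. Put $q=1+v$. By Section~\ref{sec:through}, the region consists of necks with $|\log F|=[1+o(1)]\ell$ and $|\nabla u|^2=[1+o(1)]sq/\ell$. In particular, $\beta^2$ is comparable to $1/\ell$. From \eqref{eq:hessian} and \eqref{eq:higher}, one computes
\begin{align*}
\nabla^2\varphi&=\frac fs\Bigl[(\tfrac12-\nu)\,n\otimes n+\tfrac12\ell\beta^2(g-n\otimes n)+o(1)\Bigr],\\
|\nabla\varphi|^2&=\frac\ell s\,qf^2[1+o(1)],\qquad
\langle\nabla\varphi,\nabla\varphi_\tau\rangle=\frac\ell{s^2}\,qf^2[1-\nu+o(1)],\\
\varphi_\tau&=\frac\ell s\,qf[1+o(1)]+O(s^{-1}),\qquad
\varphi_{\tau\tau}=\frac\ell{s^2}\,qf[2-\nu+o(1)]+O(s^{-2}).
\end{align*}
Also $|\Rc(n,\cdot)|=o(1/s)$ and $\Rc\ge-o(1/s)$. The conditions on $f$ give $f(\frac12-\nu)\ge-\frac3{400}$. So the quadratic form in \eqref{eq:integrand} is at least $g/(4s)$. By \eqref{eq:Udot},
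\[
\dot U-\frac U{2s}=\frac{\ell qf}{s^2}\Bigl[(\tfrac32-\nu)+f(\tfrac72-4\nu)+2f^2(1-2\nu)+o(1)\Bigr]+O(s^{-2}).
\]
The bracket is at least $\frac15$, both when $\nu\le\frac12$ and when $f\le\frac1{100}$. Finally, Lemma~\ref{lem:profile} gives $|\dot P|+|P|/s\le Cs^{-2}$ and $|B|\le Cs^{-3/2}$. So \eqref{eq:integrand} is again at least $-Cs^{-2}|w|^2$.

\smallskip
\textbf{The inner region $(v\le1)$.} Here $\varphi=K\Gamma(z)$ and $\frac12\le z\le2\ell$. Rescale parabolically by the value of $\ell/s$ at the time considered. In these units, $z=u$ and $s=\ell$ at that time. Put
\[
m=z^{-5/4}+\ell^{-1}.
\]
We claim that $\nabla^2\Gamma(z)\ge c\,m\,g$.

Where $z\ge Z$, Section~\ref{sec:through} gives $\frac12\le|\nabla z|^2\le3$. So $\beta^2$ is comparable to $1/z$. Since $\Gamma''=\frac A4z^{-5/4}\Gamma'$, formula \eqref{eq:hessian} shows that for $A\ge1$,
\[
\frac{\nabla^2\Gamma(z)}{\Gamma'(z)}\ge\Bigl(\frac1{4\ell}+\frac1{8z^{5/4}}\Bigr)n\otimes n+\frac1{4z}(g-n\otimes n)-\frac C{z^{3/2}}\,g .
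\]
This proves the claim there, with $Z$ independent of $A$. The set $z\le Z$ consists of caps close to the Bryant soliton. There $\nabla^2z$ is positive definite near the tip, and elsewhere on vectors orthogonal to $\nabla z$ (Appendix~\ref{app:bryant}). So the claim holds on these caps once $A$ is large.

From \eqref{eq:higher} for $z\ge Z$, and \eqref{eq:crude} for $z\le Z$, we obtain
\[
|z_\tau|\le C,\qquad |z_{\tau\tau}|+|\nabla z_\tau|+|\nabla\Delta\Gamma(z)|+|\nabla\Rm|\le Cm,
\]
together with $|\Rm(\nabla z,\cdot,\cdot,\cdot)|\le Cm|\nabla z|$ and $\Rc\ge-Cmg$. These constants do not depend on $K$. For large $K$, expression \eqref{eq:integrand} is therefore at least
\[
m\Bigl(cK|\nabla w|^2+cK^3|\nabla z|^2|w|^2-C(K+K^2|\nabla z|)|w|^2-CK|w||\nabla w|\Bigr).
\]
By Young's inequality, this is at least
\[
m\Bigl(c'K|\nabla w|^2+c'K^3|\nabla z|^2|w|^2-C'K|w|^2\Bigr),
\]
which is nonnegative on $z\ge Z$ when $K$ is large. On a cap, $m$ is comparable to $1$. Moreover, $\Delta z\ge c$ near the tip and $|\nabla z|\ge c$ away from it. Integrating $|w|^2\Delta z$ by parts against a cutoff near the tip gives
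\[
\int_{z\le Z}|w|^2\le C\int_{z\le Z}\bigl(|\nabla z||w||\nabla w|+|\nabla z|^2|w|^2\bigr)
\le\frac C{K^2}\int_{z\le Z}\bigl(K|\nabla w|^2+K^3|\nabla z|^2|w|^2\bigr).
\]
Hence the inner region makes a nonnegative contribution for large $K$.
\end{proof}

\subsection{Reaching later times from the initial data}

\begin{lemma}\label{lem:dense}
If $t_*<\Td(g)$ is a regular time, the tensors $h_\xi(t_*)$ are dense among smooth symmetric tensors on $\cM_{t_*}$.
\end{lemma}

\begin{proof}
Let a distribution $k_*$ annihilate them. For regular $t<t_*$, define $k(t)$ by requiring $\langle k(t),h(t)\rangle=\langle k_*,h(t_*)\rangle$ for every solution $h=O(\varrho^{E_0})$ starting at time $t$. Then $k(0)=0$, and $k$ solves \eqref{eq:adjoint} between the finitely many singular times. Away from $t_*$, Lemma~\ref{lem:max} and interior estimates give
\[
\int\varrho^E|k|\le C_E\qquad\text{for every }E .
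\]

Let $T<t_*$ be singular, and let $\zeta$ be a smooth tensor with compact support in spacetime. The solution that equals $\zeta$ at time $T-\delta$ differs from $\zeta$ at time $T+\delta$ by $o(1)\varrho^{E_0+1}$ as $\delta\to0$. This follows from Lemma~\ref{lem:max} where $\varrho$ is large, and from local estimates elsewhere. Thus $k$ has no jump at $T$. It is therefore a distributional, and hence smooth, solution across $\cM_T$. Interior estimates at the curvature scale now show that $k$ and all its derivatives are $O(\varrho^{-E})$ near time $T$, for every $E$.

Suppose that $k=0$ before $T$. At time $T+s$, a point with $\varrho\le s^{-1/2}$ has a worldline reaching back to $T$, so Taylor's formula gives $|k|=O(s^m)$ for every $m$. At all other points, $|k|\le C_Es^{E/2}$. Theorem~\ref{thm:backward} shows that $k=0$ shortly after $T$. On regular intervals, backward uniqueness is standard; it is the same argument with $\varphi=0$. By induction, $k_*=0$.
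\end{proof}

\section{Removing degenerate neckpinches}\label{sec:generic}

\subsection{Slow solutions}

We work in the charts of Lemma~\ref{lem:charts}, and again write $\tau=-\log(T-t)$. The notation $f=\cO(A(\tau))$ means that for some $\delta>0$ and every $m$, there are $C$ and $p$ such that
\[
|f|_m\le C\jy^pA(\tau)\qquad\text{on }|y|\le\delta e^{\delta\tau}.
\]
For a sequence of tensors, the constants must be uniform. Cutting $f$ off at the edge of this region changes it by $\cO(e^{-E\tau}A)$ for every $E$, because $p$ is arbitrary. So we regard all tensors as defined on $\cC$ and suppress these errors. In nonlinear expressions, we first decrease $\delta$ so that the perturbations involved are small.

Let $c_j(\tau)$ denote the coefficient of $H_j$ in $\omega(h)$.

\begin{lemma}\label{lem:linear}
Let $E>-\frac12$ with $E\notin\{0,\frac12,1\}$, and put $A(\tau)=e^{E(\tau-\tau_0)}$. Suppose that $h(\tau_0)=\cO(1)$ and $(\partial_\tau-\cL)h=\cO(A)$ on $[\tau_0,\tau_1]$. For each $j$ with $1-j/2>E$, suppose that $c_j(\tau_1)=O(A(\tau_1))$, or that $\tau_1=\infty$ and $c_j=o(e^{(1-j/2)\tau})$.

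Then $\omega(h)=\cO(A)$. If $E>0$, then $h=\cO(A)$.
\end{lemma}

\begin{proof}
One has $c_j'=(1-j/2)c_j+O(A)$. Integrate backward from $\tau_1$ when $1-j/2>E$. Integrate all other components forward from $\tau_0$, using \eqref{eq:semigroup}. The equation for $\omega(h)\sigma$ decouples from the rest, which gives the assertion for $E<0$.
\end{proof}

We identify a solution $h=O(\varrho^{E_0})$ of the Lichnerowicz heat equation with $e^\tau\Psi_\tau^*h$. If $h=\cO(A)$, then Lemma~\ref{lem:charts} gives
\begin{equation}\label{eq:perturbed}
(\partial_\tau-\cL)h=\cO(e^{-\alpha\tau}A).
\end{equation}
At a two-sided worldline, we call $h$ \emph{slow} if $h=\cO(e^{\nu\tau})$ for some $\nu<\frac12$. At a one-sided worldline, we call $h$ \emph{slow} if $h=\cO(e^{\nu\tau})$ for every $\nu>0$, and $\omega(h)=\cO(e^{-\nu\tau})$ for some $\nu>0$. Two choices of charts differ by isometries of $\cC$ preserving $|y|$, up to $\cO(e^{-\alpha\tau})$. So slowness does not depend on the choice. The solution $\Rc$ appears in the charts as $e^\tau[\sigma/2+\cO(e^{-\alpha\tau})]$, and is not slow.

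\begin{lemma}\label{lem:transverse}
Let $\gamma$ be a degenerate worldline pinching at time $\Td(g)$. There is a tensor $\xi$ such that no nontrivial linear combination of $h_\xi$ and $\Rc$ is slow at $\gamma$.
\end{lemma}

\begin{proof}
Let $j_*=1$ if $\gamma$ is two-sided, and $j_*=2$ if it is one-sided. Fix an even bump function $\chi\ge0$, and let $h_*=\chi H_{j_*}\sigma$. This tensor descends to the flow through any late chart, and its $H_{j_*}$ coefficient is positive.

Take regular times corresponding to $\tau_*\to\infty$. By Lemma~\ref{lem:dense}, we can choose $\xi=\xi(\tau_*)$ so that $h_\xi(\tau_*)$ approximates $h_*$, extended by zero, as closely as we like. By Lemma~\ref{lem:max}, we then have $h_\xi=\cO(e^{E_0(\tau-\tau_*)})$, uniformly in $\tau_*$.

If the lemma fails, there are numbers $c=c(\tau_*)$ for which
\[
h=\frac{h_\xi+2c\,e^{-\tau_*}\Rc}{1+|c|}
\]
is slow. These solutions obey the same uniform bound. Slowness supplies the conditions at infinity in Lemma~\ref{lem:linear}. Applying that lemma and \eqref{eq:perturbed} finitely many times lowers the exponent $E_0$ to $1-j_*/2+\alpha/2$. We can now integrate the equations for $c_0$ and $c_{j_*}$ back from infinity, obtaining
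\[
|c_0(\tau_*)|+|c_{j_*}(\tau_*)|=O(e^{-\alpha\tau_*}).
\]
But $h(\tau_*)=(h_*+c\sigma)/(1+|c|)+o(1)$. The estimate for $c_0$ shows that $c$ is bounded. The estimate for $c_{j_*}$ is then impossible.
\end{proof}

\subsection{Comparing two degenerate neckpinches}

Let $\gamma$ be an $N$-degenerate worldline of $\cM(g)$ pinching at time $T$, and put $t_0=T-e^{-N-1}$.

\begin{lemma}\label{lem:separate}
Suppose that $g_i\to g$, $\eps_i\searrow0$, and $(g_i'-g_i)/\eps_i\to\xi$. Let $\gamma_i\subset\cM(g_i)$ and $\gamma_i'\subset\cM(g_i')$ be $N$-degenerate worldlines of the same type as $\gamma$. Assume that they converge to $\gamma$, with pinching times $T_i,T_i'\to T$.

In the two-sided case, assume also that there are points $x_i,x_i'$ at time $t_0$ with $d(\Pi_i(x_i),x_i')\le C\eps_i$, whose worldlines stay in the cores of $\gamma_i,\gamma_i'$ until $\tau=2|\log\eps_i|/(1+\alpha)$.

Then some nontrivial linear combination of $h_\xi$ and $\Rc$ is slow at $\gamma$.
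\end{lemma}

\begin{proof}
Put $\eps=\eps_i+|T_i'-T_i|$. Along a subsequence, $\eps_i/\eps\to e_1$ and $(T_i'-T_i)/\eps\to e_2$, where $e_1+|e_2|=1$. We show that $h=e_1h_\xi-2e_2\Rc$ is slow.

We drop the index $i$, and compare the two flows at equal values of their respective rescaled times $\tau\in[\tau_0,\tau_1]$. Here $\tau_0=N+2$, and $\tau_1$ is defined by
\begin{equation}\label{eq:tau1}
e^{-\alpha\tau_1}=\eps e^{\nu_0\tau_1},\qquad
\nu_0=\begin{cases}(1-\alpha)/2&\text{(two-sided)},\\-\alpha/2&\text{(one-sided)}.\end{cases}
\end{equation}
In the two-sided case, we compose the charts with isometries of $\cC$ so that $o$ lies on the worldlines of $x$ and $x'$. Then $V(o)=V'(o)=0$, and the bounds $\cO(e^{-\alpha\tau})$ persist. In the one-sided case, every construction below is $\iota$-equivariant. Write $d=G'-G$ and $W=V'-V$.

\smallskip
\emph{Step 1: a first estimate.} Let $\tau_2$ be a small multiple of $|\log\eps|$. For $\tau\le\tau_2$, replace $\Psi'_\tau$ by $\Pi\circ\Psi_\tau$, followed by the flow of $\partial_t$ for time $T'-T$. By (F4) and interior estimates, $d,W=\cO(\eps e^{E_0\tau})$. In the two-sided case, Gronwall's inequality keeps the worldline of $x'$ within $C\eps e^{E_0\tau}$ of $o$, and we recenter on it.

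Near $\tau_2$, the new and old charts for $g'$ differ by a fixed isometry of $\cC$, up to $\cO(e^{-\alpha\tau})$. In the two-sided case, this is because they share their base point. In the one-sided case, two equivariant charts with overlapping cores have nearly the same central projective plane; so by continuity, the cores keep overlapping. Compose the old charts with this isometry, and interpolate on $[\tau_2-1,\tau_2]$. For a large $E$ and a small $\delta>0$, we now have
\begin{equation}\label{eq:twobounds}
d,W=\cO(\eps e^{E\tau})\qquad\text{and}\qquad d,W=\cO(\eps^{2\delta})
\end{equation}
on all of $[\tau_0,\tau_1]$. Fix $\alpha_1\in(0,\alpha)$, independent of $i$, with $\eps^\delta\le e^{-\alpha_1\tau_1}$.

\smallskip
\emph{Step 2: lowering the exponent.} Let $\max\{E-\alpha_1,\nu_0,0\}<E'<E$, with $E'\notin\{\frac12,1\}$. We show that a change of $\Psi'$ of size $\cO(\eps e^{E\tau})$ replaces $E$ by $E'$ in \eqref{eq:twobounds}. The second bound will lose only a factor $|\log\eps|$. So the step can be repeated any fixed number of times with the same $\alpha_1$.

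Let $\mathcal R$ stand for any term that is $\cO(\eps e^{(E-\alpha_1)\tau})$. Subtracting the two equations \eqref{eq:rescaled} gives
\[
(\partial_\tau-\cL)d=L_Z\bg+\mathcal R,\qquad Z=-W-\dt d .
\]
Solve $(\partial_\tau-\cL_1)X=Z^\perp$ with $X(\tau_0)=0$, where $Z^\perp$ is $Z$ minus its component along the eigenfield $\partial_y$. By Appendix~\ref{app:cyl}, $X$ satisfies both bounds \eqref{eq:twobounds}, up to the factor $|\log\eps|$ in the second. In the one-sided case, $Z^\perp=Z$ by symmetry. In the two-sided case, let $\mathfrak p$ be spanned by $\partial_y$ and two rotation fields of $S^2$ that are independent at $o$. We subtract from $X$ a time-dependent element of $\mathfrak p$ to arrange $X(o)=0$.

By \eqref{eq:intertwine}, the tensor $\tilde d=d-L_X\bg$ satisfies
\[
(\partial_\tau-\cL)\tilde d=\mathcal R,\qquad\omega(\tilde d)=\omega(d).
\]
To bound $\omega(d)$ at $\tau_1$, consider the largest sectional curvature at each point. For both metrics it equals $\frac12+O(e^{-\alpha\tau_1})$, whatever changes of chart have been made. By the Gauss equation and Gauss--Bonnet, its linearization at $\bg$ in the direction $d$ has spherical average $-\frac12\omega(d)$. Hence \eqref{eq:tau1} gives
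\begin{equation}\label{eq:terminal}
|\omega(d)(\tau_1)|\le C\eps e^{\nu_0\tau_1}+|\mathcal R| .
\end{equation}
Lemma~\ref{lem:linear} now yields $\tilde d=\cO(\eps e^{E'\tau})$.

Replace $\Psi'$ by $\Psi'\circ\exp(-X)$. The new difference of metrics is $\tilde d+\mathcal R$. The new difference of velocities is
\[
W+\partial_\tau X+[Y,X]+\mathcal R=-\dt\tilde d+\mathcal R+Q .
\]
Here $Q=0$ in the one-sided case, and $Q\in\mathfrak p$ in the two-sided case. In the latter case, both velocities still vanish at $o$, so $Q=O(\eps e^{E'\tau})$. This completes the step.

\smallskip
\emph{Step 3: the limit.} After finitely many repetitions, $d,W=\cO(\eps e^{\nu\tau})$. Here $\nu<\frac12$ in the two-sided case, and $\nu>0$ is as small as we like in the one-sided case. In the latter case, \eqref{eq:terminal} and Lemma~\ref{lem:linear} also give $\omega(d)=\cO(\eps e^{-\alpha_1\tau/4})$.

Divide by $\eps$, let $i\to\infty$ along a subsequence, and call the limits $d$ and $W$ again. Since $\tau_2\to\infty$, equation \eqref{eq:derivative} shows that before any change of gauge the limits would be $h$ and $-\dt_Gh$. Let $X$ now denote the limit of the total change of gauge, including the recentering in Step 1, divided by $\eps$. It grows at most exponentially, and
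\[
d=h-L_XG,\qquad W=-\dt_Gh+\partial_\tau X+[Y+V,X].
\]
Eliminating $h$, we see that $X=\cO(e^{E\tau})$ implies
\[
(\partial_\tau-\cL_1)X=\cO(e^{\nu\tau}+e^{(E-\alpha)\tau}).
\]
We integrate this forward repeatedly.

In the two-sided case, we reach $X=\cO(e^{(1+\alpha)\tau/2})$. One more integration gives $X^\perp=\cO(e^{\nu'\tau})$ with $\nu'<\frac12$. As $\partial_y$ is Killing for $\bg$, the tensor $h=d+L_{X^\perp}\bg+L_X(G-\bg)$ is slow.

In the one-sided case, $X=X^\perp$, so we reach $X=\cO(e^{\nu\tau})$. Then $h=\cO(e^{\nu\tau})$ and $\omega(h)=\omega(d)+\cO(e^{(\nu-\alpha)\tau})$. Again $h$ is slow.
\end{proof}

\subsection{Proof of the main theorem}

By Lemma~\ref{lem:lsc}, the set $\{\Td>T_*\}$ is open in $\cG$. By Theorem~\ref{thm:through}, its members have all the properties in Theorem~\ref{thm:main}. Since $\cG$ is a Baire space, it remains to prove the following.

\begin{lemma}
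The set $\{\Td\le T_*\}$ is meager in $\cG$.
\end{lemma}

\begin{proof}
Fix $N$ and one of the two types. Let $\mathfrak B$ be the set of metrics with $\Td\le T_*$ that have an $N$-degenerate worldline of this type pinching at time $\Td$. Choose one such worldline for each member of $\mathfrak B$. It suffices to show that $\mathfrak B$ is nowhere dense.

Suppose that $\mathfrak B$ is dense in some open set. A lower semicontinuous function on a Baire space has a dense set of continuity points. Choose a continuity point $g$ of $\Td$ in this open set, and put $T=\Td(g)$. Let $\Sigma$ be the set of $N$-degenerate worldlines of $\cM(g)$ of the given type that pinch at $T$. Identified with a subset of $\cM(g)_{t_0}$, it is compact. The chosen worldlines of metrics tending to $g$ accumulate only at $\Sigma$.

We claim that for each $\gamma\in\Sigma$, the members of $\mathfrak B$ close enough to $g$, with chosen worldline close enough to $\gamma$, form a nowhere dense set. By compactness, finitely many such sets then cover $\mathfrak B$ near $g$, which is a contradiction.

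Suppose that the claim fails at $\gamma$, and let $\xi$ be given by Lemma~\ref{lem:transverse}. For neighborhoods shrinking to $g$ and $\gamma$, the corresponding sets $\mathfrak B_i$ have closures with nonempty interior. So the closure of $\mathfrak B_i$ contains a segment
\[
\{\hat g_i+\vartheta\xi:0\le\vartheta\le\vartheta_i\},\qquad \hat g_i\to g,\quad \vartheta_i\searrow0 .
\]
In the one-sided case, choose $g_i,g_i'\in\mathfrak B_i$ very close to its endpoints. Lemma~\ref{lem:separate} then contradicts the choice of $\xi$.

In the two-sided case, we need common coordinates for the different flows. Cover a neighborhood of the core of $\gamma$ at time $t_0$ by finitely many small patches, in each of which the distances to three marked points are coordinates. By (F1), we can take the marked points on worldlines starting at time zero. Following worldlines from the same points of $M$ defines marked points, and hence coordinates, in every nearby flow. Suppose that two such flows have initial metrics differing by $O(\eps)$ in $C^\infty$. By (F4), the map $\Pi$ between them displaces the marked points and distorts distances by $O(\eps)$. Thus it preserves the coordinates up to $O(\eps)$.

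Fix $i$, and choose $n$ members of $\mathfrak B_i$ very close to points of the segment with spacing $\vartheta_i/n$. Put
\[
\tau^\sharp=\frac2{1+\alpha}\log\frac n{\vartheta_i}.
\]
For each of these $n$ flows, consider the points at time $t_0$ whose worldlines stay in the core until $\tau^\sharp$. The field $Y+V$ points outward at $|y|=1$ and has divergence $\frac12+O(e^{-\alpha\tau})$. So these points form a set of volume at least
\[
c\,e^{-\tau^\sharp/2}=c\,(\vartheta_i/n)^{1/(1+\alpha)}.
\]
The sum of the $n$ volumes tends to infinity with $n$. For large $n$, two of the sets therefore contain points $x_i,x_i'$ with the same coordinates in some patch.

Call the two metrics $g_i,g_i'$, and let $\eps_i\in[\vartheta_i/n,\vartheta_i]$ be the difference of their parameters. Then $2|\log\eps_i|/(1+\alpha)\le\tau^\sharp$, and all hypotheses of Lemma~\ref{lem:separate} hold. This again contradicts the choice of $\xi$.
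\end{proof}

Intersecting the resulting open dense sets over integers $T_*$ gives the last assertion of Theorem~\ref{thm:main}, and completes its proof.

\appendix

\section{The linearized flow on the cylinder}\label{app:cyl}

Let $\dt h=\operatorname{div}h-\frac12\nabla\operatorname{tr}h$, computed with $\bg$ unless another metric is indicated. The linearization of $-2\Rc$ is $\Delta_Lh-L_{\dt h}\bg$. Define
\[
\cL h=\Delta_Lh+h-L_Yh,\qquad \cL_1X=\dt(L_X\bg)-[Y,X]=\Delta X+\Rc(X)-[Y,X].
\]
Taking a Lie derivative of the soliton equation $L_Y\bg=\bg-2\Rc(\bg)$ gives the first identity in
\begin{equation}\label{eq:intertwine}
\cL(L_X\bg)=L_{\cL_1X}\bg,\qquad \omega(L_X\bg)=0 .
\end{equation}
The second is the divergence theorem on $S^2$.

Write $\cL=\cA+\cB$, where $\cA=\partial_y^2-\frac y2\partial_y$ and $\cB$ acts on $S^2$. The operator $\cA$ has eigenvalue $-j/2$ on the Hermite polynomial of degree $j$. With $\lambda_l=l(l+1)/2$, the spectrum of $\cB$ is as follows.
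\begin{center}
\begin{tabular}{cccc}
\hline
$f\sigma$ & $f\,dy^2$ & mixed components & trace-free on $S^2$\\
\hline
$1-\lambda_l\ (l\ge0)$ & $-\lambda_l\ (l\ge0)$ & $\frac12-\lambda_l\ (l\ge1)$ & $\le-1$\\
\hline
\end{tabular}
\end{center}
Thus $\cL$ has eigenvalue $1$ on $\sigma$ and $\frac12$ on $H_1\sigma$. Its kernel is spanned by $H_2\sigma$, $dy^2$, and the tensors $f\sigma$ with $f$ a first spherical harmonic.

Let $\|h\|_{m,p}=\sup\jy^{-p}|h|_m$, with $p\ge3$. If $h$ is orthogonal to all these modes for the Gaussian measure, then
\begin{equation}\label{eq:semigroup}
\|e^{\tau\cL}h\|_{m,p}\le C_{m,p}\,e^{-\tau/2}\|h\|_{m,p}.
\end{equation}
To see this, use Mehler's formula
\[
e^{\tau\cA}f(y)=\int f\bigl(e^{-\tau/2}y+\sqrt{1-e^{-\tau}}\,x\bigr)\,d\mathfrak m(x).
\]
If $|f|\le\jy^p$ and $\tau\ge1$, its $j$th derivative is at most $Ce^{-j\tau/2}\langle e^{-\tau/2}y\rangle^p$. Suppose that $f$ is orthogonal to polynomials of degree less than $j\le3$. Then the lower derivatives have Gaussian mean zero. Integrating $j$ times for $|y|\le e^{\tau/2}$, and using the direct bound elsewhere, gives $\|e^{\tau\cA}f\|_{m,p}\le Ce^{-j\tau/2}$. Apply this with $j=3$ where $\cB=1$, with $j=1$ where $\cB=0$, and with $j=0$ where $\cB\le-\frac12$. This proves \eqref{eq:semigroup}, the case $\tau\le1$ being standard.

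Similarly, $\cL_1=\cA+\Delta_{S^2}+\frac12$, and $\Delta_{S^2}\le-\frac12$ on vector fields tangent to $S^2$. The only positive eigenvalue of $\cL_1$ is therefore $\frac12$, with eigenfield $\partial_y$. The same argument shows that $e^{\tau\cL_1}$ is uniformly bounded in these norms on the orthogonal complement of $\partial_y$.

\section{The Bryant soliton}\label{app:bryant}

The Bryant soliton is rotationally symmetric, has positive sectional curvature, and is asymptotically cylindrical at the curvature scale, with $R\to0$ at infinity \cite[Chapter~1]{CCG07}. It has a potential function $f$ satisfying
\[
\Rc=\nabla^2f,\qquad R+|\nabla f|^2=R_{\max},\qquad\nabla R=-2\Rc(\nabla f).
\]
So $1/R$ has a nondegenerate minimum at the tip and a positive radial derivative elsewhere. The distance spheres are strictly convex. Hence $\nabla^2(1/R)$ is positive definite on their tangent planes.

Because the soliton moves along $\nabla f$, one has $|\partial_t(1/R)|=|\nabla(1/R)|\,|\nabla f|$. The left side tends at infinity to its cylindrical value $1$. Therefore
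\begin{equation}\label{eq:bryant}
R_{\max}\,|\nabla(1/R)|^2\to1\qquad\text{at infinity}.
\end{equation}

\end{document}
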